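# The arithmetic standard conjectures for torus actions with isolated fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gillet–Soulé arithmetic hard Lefschetz and Hodge index conjectures, in every codimension, for smooth projective arithmetic varieties carrying a torus action with isolated fixed points, and for every invariant ample hermitian line bundle. The result also covers all Grassmannians and generalized flag varieties with their natural metrics. The proof uses an arithmetic residue formula to reduce the conjectures to the signs of the heights of the fixed points.

## 1. Introduction

Let $X$ be a regular projective arithmetic variety of relative dimension $d$. Write $A^p(X)=\widehat{CH}^p(X)_{\mathbb R}$ for the real arithmetic Chow groups of [GS94], and $\deg$ for the arithmetic degree. Let $\ell=\hat c_1(\bar L)$ for a hermitian line bundle $\bar L$. The arithmetic standard conjectures are the following statements, for $2p\le d+1$.

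**(HL)** The map $\ell^{d+1-2p}:A^p(X)\to A^{d+1-p}(X)$ is bijective.

**(HI)** If $0\ne z\in A^p(X)$ and $z\ell^{d+2-2p}=0$, then $(-1)^p\deg(z^2\ell^{d+1-2p})>0$.

Gillet and Soulé [GS94] first conjectured these for a suitable metric. The precise form [So, §5.3], which we study, predicts them whenever $\bar L$ is arithmetically ample.

### Previous results

- For arithmetic surfaces, the conjectures follow from the index theorem of Faltings [Fa] and Hriljac [Hr]. Moriwaki [Mo] proved (HI) for $p=1$ in all dimensions, and Yuan–Zhang [YZ] gave an adelic version.
- Künnemann [Ku95] reduced the conjectures to Arakelov Chow groups and proved them for projective spaces.
- Künnemann–Maillot [KM] and Takeda [Ta] proved them for cellular varieties after multiplying the metric by a sufficiently small constant. Takeda points out the difficulty of comparing that constant with arithmetic ampleness.
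- Kresch and Tamvakis [KT] proved them for the Grassmannian of lines with its Plücker metric, using estimates for Racah polynomials. They note that their criterion does not suffice for more general Grassmannians.

To my knowledge, the precise form was open for general Grassmannians, flag varieties and toric varieties.

### New results

Let $K$ be a number field and $S=\operatorname{Spec}\mathcal O_K$.

**Theorem A.** *Let $X$ be smooth and projective over $S$, with geometrically connected fibres of dimension $d\ge1$. Let a split torus $T$ act on $X$ with $X^T$ finite over $S$. Let $L$ be an ample $T$-linearized line bundle, with a metric of positive curvature that is invariant under the maximal compact subgroup of $T(\mathbb C)$. If every component of $X^T$ has height $\ge0$, then (HL) and (HI) hold for all $p$.*

The height condition is automatic if $\bar L$ is arithmetically ample. The theorem applies, for example, to all smooth projective toric schemes and to Hilbert schemes of points on smooth projective toric surfaces.

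**Corollary B.** *(HL) and (HI) hold for every flag scheme $G/P$ of a Chevalley group and every ample line bundle with its natural homogeneous metric. In particular, they hold for every Grassmannian with its Plücker metric.*

**Corollary C.** *Let $X,T,L$ be as in Theorem A, and give $L$ any metric of positive curvature, invariant or not. Suppose that some power of $L$ has integral $T$-eigensections of supremum norm $<1$ without common zeros on $X_K$. Then (HL) and (HI) hold.*

The case of an arbitrary non-invariant ample metric is not settled here.

### Method

The main idea comes from Köhler and Roessler [KR]: under a torus action, an arithmetic intersection number is a contribution of the fixed scheme plus an archimedean anomaly. We use this to prove inequalities, by making the anomaly negligible.

We attach to $\ell$ a number $\lambda(X,\ell)$ whose positivity implies the conjectures, and show that $\lambda$ is concave. Concavity gives $\lambda(X,\ell)\ge\lambda(X_N,\ell)$, where $X_N\to\mathbb P^N$ is the bundle with fibre $X$ associated with a one-parameter subgroup. A residue formula then shows that $\lambda(X_N,\ell)\to0$ if the fixed points have height zero.

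Several other ideas are borrowed. The spaces $X_N$ are those of equivariant intersection theory [EG]. Cutting by eigenfunctions is as in Brion [Bri]. The limit $N\to\infty$ is a form of Witten's deformation [Wi]. A finite-dimensional counterpart of our concavity theorem, the convexity of components of the Hodge–Riemann locus, appears in Larson–Stapledon [LS].

## 2. Preliminaries

In §§2–3, $X$ is any smooth projective $S$-scheme with geometrically connected fibres of dimension $d$. We write $X(\mathbb C)=\coprod_\sigma X_\sigma$. Forms of type $(p,p)$ are real and are multiplied by $(-1)^p$ under the complex conjugation of $X(\mathbb C)$.

### Intersection theory

Let $c$ be the curvature map on $A=A(X)$, and $a$ the usual map from forms to $A$ [GS90]. Then
$$c(a(\eta))=dd^c\eta,\qquad a(\eta)z=a(\eta\wedge c(z)),\qquad \deg a(\eta)=\tfrac12\int_{X(\mathbb C)}\eta .$$
The quotient $A/\operatorname{im}a$ is $H=H(X):=CH(X)_{\mathbb R}$. We write $[z]$ for the image of $z$ in $H$. Put $\varepsilon=a(2/[K:\mathbb Q])$. Then $\varepsilon^2=0$, and for $z\in A^d$ the number $\deg(\varepsilon z)$ is the degree of $z$ on $X_K$.

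We use the height pairing $\deg(z\mid Z)$ between $A^\delta$ and cycles of absolute dimension $\delta$ [BGS, §2.3]. It is compatible with restriction to regular subschemes containing $Z$. If $Z$ is integral and $s$ is a nonzero rational section of a hermitian line bundle $\bar{\mathcal L}$ on $Z$, then
$$\deg(z\,\hat c_1(\bar{\mathcal L})\mid Z)=\deg(z\mid\operatorname{div}s)-\int_{Z(\mathbb C)}\log\|s\|\,c(z).\tag{2.1}$$
Also,
$$\deg(yz)=\deg(y\mid Z)\qquad\text{if }c(y)=0\text{ and }[z]=[Z].\tag{2.2}$$

Call $X$ *Tate* if $H(X)\to H^*(X_\sigma,\mathbb R)$ is bijective for every $\sigma$.

**Lemma 2.1.** *(a) If all fibres of $X\to S$ are cellular with the same number of cells, then $X$ is Tate.*

*(b) If $X$ is Tate, multiplication by $\varepsilon$ identifies $H^{p-1}$ with the kernel of $c$ on $A^p$.*

*Proof.* (a) The assertion for $CH(X_K)_{\mathbb R}$ follows from [Fu, 1.9.1 and 19.1.11]. It remains to show that vertical classes vanish in $H$. Lift a homogeneous basis of $CH(X_K)_{\mathbb R}$ to $H$ and restrict it to a closed fibre $X_v$. Intersection numbers are preserved, so the restrictions are independent. By the count of cells they span $CH(X_v)_{\mathbb R}$. Hence every class supported on $X_v$ is divisible by $[X_v]$, which is zero because the class group is finite.

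(b) An element of $\ker c$ is $a(\eta)$ with $dd^c\eta=0$, and we may take $\eta$ harmonic. It is therefore a sum of terms $a(f)y$ with $f$ locally constant. By Dirichlet's unit theorem, $a(f)\in\mathbb R\varepsilon$. The product $\varepsilon y$ depends only on $[y]$, and it determines $[y]$ by Poincaré duality. ∎

Assume from now on that $X$ is Tate. By the $dd^c$-lemma, a closed $(p,p)$-form is a curvature exactly when its classes on all the $X_\sigma$ come from one element of $H^p$.

### Hodge theory

Call $\ell\in A^1$ *positive* if $\omega=c(\ell)$ is a Kähler form. In §§2–3 put $k=d+1-2p$.

For $2p\le d$, let $\operatorname{Prim}^p=\ker(\ell^k:H^p\to H^{p+k})$. The harmonic representative $h$ of a class in $\operatorname{Prim}^p$ satisfies
$$h\,\omega^k=0,\qquad \Lambda h=0,\qquad (-1)^ph^2\omega^{k-1}=(k-1)!\,|h|^2\,\omega^d/d!,\tag{2.3}$$
where $\Lambda$ is the adjoint of multiplication by $\omega$.

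We need the following theorem of Künnemann ([Ku94, Lemma 10.4] and [Ku95, Theorem 1.2]; see also [Zh, §1.2]).

> For $2p\le d+1$, multiplication by $\omega^k$ is a bijection from $dd^c$-exact $(p,p)$-forms to $dd^c$-exact $(p+k,p+k)$-forms. If $dd^c\eta\neq0$ has type $(p,p)$ and $\omega^{k+1}dd^c\eta=0$, then $(-1)^p\int\eta\wedge dd^c\eta\wedge\omega^k>0$.

Let $\bar A\subset A$ consist of the classes with harmonic curvature. Let $E$ consist of the $a(\eta)$ with $\eta$ orthogonal to all harmonic forms. Then $A=\bar A\oplus E$ is an $\ell$-stable decomposition, orthogonal for the intersection pairing. The map $c$ identifies $E$ with the $dd^c$-exact forms, so Künnemann's theorem gives (HL) and (HI) on $E$.

By Lemma 2.1 there is an exact sequence
$$0\to H^{p-1}\xrightarrow{\ \varepsilon\ }\bar A^p\to H^p\to0.$$
Thus $\bar A$ is finite-dimensional and its intersection pairing is perfect.

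## 3. A concave threshold

Let $\ell$ be positive. For $x\in\operatorname{Prim}^p$ choose a *harmonic lift* $z\in\bar A^p$, and set
$$q(x)=(-1)^p\deg(z^2\ell^k),\qquad b(x)=(-1)^pk\deg(\varepsilon z^2\ell^{k-1}).$$
Both quadratic forms are independent of the lift, and $b$ is positive definite by (2.3). The form $q$ already occurs in [KT]. Define
$$\lambda(\ell)=\lambda(X,\ell)=\min\{q(x)/b(x):\ 2p\le d,\ 0\ne x\in\operatorname{Prim}^p\}.$$
Then $\lambda(\ell+\gamma\varepsilon)=\lambda(\ell)+\gamma$ for $\gamma\in\mathbb R$. Primitive subspaces and harmonic representatives vary smoothly in a smooth family of Kähler forms, so $\lambda$ is continuous along line segments.

**Lemma 3.1.** *If $\lambda(\ell)>0$, then (HL) and (HI) hold. If $\lambda(\ell)=0$, then (HI) holds with $\ge$ in place of $>$.*

*Proof.* It suffices to work in $\bar A$. Suppose $\lambda(\ell)>0$. If $z\in\bar A^p$, $k\ge1$ and $z\ell^k=0$, then $[z]$ is primitive and $q([z])=0$. Hence $z=\varepsilon y$, and classical hard Lefschetz gives $[y]=0$. Equality of dimensions now proves (HL).

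Let $\pi_p=\dim\operatorname{Prim}^p$, with $\pi_p=0$ if $p<0$ or $2p=d+1$. For the nondegenerate form $\deg(zz'\ell^k)$ on $\bar A^p$, the subspace $I=\varepsilon H^{p-1}$ is isotropic, and $I^\perp/I=\operatorname{Prim}^p$. The signature is therefore $(-1)^p\pi_p$.

The decomposition $\bar A^p=\ker\ell^{k+1}\oplus\ell\bar A^{p-1}$ is orthogonal. Its first summand thus has signature $(-1)^p(\pi_p+\pi_{p-1})$ and dimension $\pi_p+\pi_{p-1}$. This proves (HI).

For any positive $\ell$, the map $\ell^{k+1}$ is injective on $H^{p-1}$ and $H^{p-2}$, hence on $\bar A^{p-1}$. By duality, $\ell^{k+1}:\bar A^p\to\bar A^{p+k+1}$ is surjective. So the kernel of $(\ell+\gamma\varepsilon)^{k+1}$ on $\bar A^p$ varies continuously with $\gamma$. Letting $\gamma\downarrow0$ proves the second assertion. ∎

**Lemma 3.2.** *Let $f\ge0$ be a smooth function, with $\ell$ and $\ell+a(f)$ positive. Then $\lambda(\ell+a(f))\ge\lambda(\ell)$. The inequality is strict if $f>0$ on a dense set.*

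*Proof.* Along $\ell_\tau=\ell+\tau a(f)$, neither $\operatorname{Prim}^p$ nor $b$ changes. Fix $x\in\operatorname{Prim}^p$ and choose harmonic lifts $z_\tau=z_0+a(\eta_\tau)$ depending smoothly on $\tau$. Since $c(z_\tau\ell_\tau^k)=0$, the variation of $\eta_\tau$ does not contribute to the derivative of $q$. Hence
$$\frac{d}{d\tau}q_\tau(x)=(-1)^p\frac k2\int f\,c(z_\tau)^2c(\ell_\tau)^{k-1}.$$
Now apply (2.3). ∎

**Theorem 3.3.** *The function $\lambda$ is concave on the cone of positive classes.*

*Proof.* Let $\ell$ be positive, $m\in A^1$ and $\ell_\tau=\ell+\tau m$. A continuous function whose upper symmetric second derivative is everywhere $\le0$ is concave. So it suffices to find $\gamma\in\mathbb R$ with
$$\lambda(\ell_\tau)\le\lambda(\ell)+\gamma\tau+O(|\tau|^3).$$
We may add multiples of $\varepsilon$ to $\ell$ and $m$, since this changes $\lambda(\ell_\tau)$ by an affine function. In particular, assume $\lambda(\ell)=0$.

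*Step 1: a null vector.* For some $p$, the semidefinite form $q$ has a nonzero vector in its radical. A harmonic lift $z_1$ of that vector satisfies $z_1\ell^k=\varepsilon w$, where $w\in H^{d-p}$ is orthogonal to $\operatorname{Prim}^p$. Thus $w\in\ell^kH^{p-1}$, and changing the lift makes $z_1\ell^k=0$.

So $\mathcal N=\ker(\ell^k|A^p)\subset\bar A^p$ is nonzero. It injects into $\operatorname{Prim}^p$, so $b$ is positive definite on it. Diagonalize the form $\deg(zz'm\ell^{k-1})$ on $\mathcal N$ with respect to $b$. After adding a multiple of $\varepsilon$ to $m$, we obtain $0\ne z\in\mathcal N$ with $zm\ell^{k-1}$ orthogonal to $\mathcal N$.

By duality on $\bar A$ and (HL) on $E$, there is $y\in A^p$ with
$$y\ell^k=zm\ell^{k-1}.$$
Put $w_\tau=z-k\tau y$. The polynomial $w_\tau\ell_\tau^k$ is divisible by $\tau^2$.

*Step 2: the second variation.* Put $v=zm-y\ell$. Then $v\ell^{k-1}=0$ and $y\ell^{k+1}=0$. If $k\ge2$, we also have $v^2\ell^{k-2}=z^2m^2\ell^{k-2}-y^2\ell^k$. Expanding gives
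$$\deg(w_\tau^2\ell_\tau^k)=\tau^2\left[\binom k2\deg(v^2\ell^{k-2})-\binom{k+1}2\deg(y^2\ell^k)\right]+O(|\tau|^3),$$
where the first term is omitted if $k=1$. Apply the weak inequality of Lemma 3.1 to $v$ in degree $p+1$ and to $y$ in degree $p$. It shows that $(-1)^p$ times the bracket is $\le0$.

*Step 3: harmonic lifts.* The maps $\ell_\tau^k:H^p\to H^{p+k}$ are surjective. So there is a smooth family of $\ell_\tau$-primitive classes $x_\tau=[w_\tau]+O(\tau^2)$. Their harmonic representatives satisfy
$$h_\tau=c(w_\tau)+\tau\phi+O(\tau^2)$$
in $C^\infty$, with $\phi$ exact. Multiplying by $c(\ell_\tau)^k$ gives $\phi\,\omega^k=0$. Hence $\phi=0$ by Künnemann's theorem.

Using a fixed Green operator, we obtain harmonic lifts $w_\tau+\tau^2r_\tau$ of $x_\tau$. Here $r_\tau$ is a bounded combination of finitely many fixed classes, plus $a(\eta_\tau)$ with $\eta_\tau$ bounded in $C^\infty$. By Steps 1 and 2,
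$$q_\tau(x_\tau)=(-1)^p\deg(w_\tau^2\ell_\tau^k)+O(\tau^4)\le O(|\tau|^3).$$
Since $b_\tau(x_\tau)\to b([z])>0$, the required bound follows. ∎

## 4. A residue formula

In §§4–6, $X$ and $\bar L$ are as in Theorem A, without the height condition. We assume that $T=\mathbb G_m$ and that $X^T$ is a disjoint union of sections. Let $F$ be the set of these sections, and put $\operatorname{ht}(P)=\deg(\ell|_P)$ for $P\in F$.

By the Białynicki-Birula theorem, valid over any field [Bro, Theorem 3.2], every fibre of $X$ is cellular with $|F|$ cells.

### The spaces $X_M$

For $M\ge0$ let
$$X_M=\big((\mathbb A^{M+1}\smallsetminus0)\times X\big)/\mathbb G_m\longrightarrow\mathbb P^M_S.$$
This is a Zariski locally trivial bundle with fibre $X$. It is smooth and projective over $S$, and it is Tate by Lemma 2.1. The coordinate inclusions give $X=X_0\subset X_1\subset\cdots$. An invariant cycle $Z$ on $X$ gives a cycle $Z_M$ on $X_M$.

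Give $\mathbb C^{M+1}$ the norm
$$\|u\|^2=|u_0|^2+\sum_{i=1}^M e^{-(1+1/2+\dots+1/i)}|u_i|^2 .$$
Let $t=\hat c_1(\overline{\mathcal O(1)})$ for the induced metric, and $\theta=c(t)$. For the standard norm, the mean of $\log(|u_i|^2/|u|^2)$ on $\mathbb P^i(\mathbb C)$ is $-(1+\dots+1/i)$. With our norm, the section $u_i$ of $\mathcal O(1)$ therefore satisfies
$$\int_{\mathbb P^i(\mathbb C)}\log\|u_i\|\,\theta^i=0.\tag{4.1}$$
By (2.1) it follows that $t^{M+1}=0$ on $\mathbb P^M_S$, hence on $X_M$.

Write $X_M(\mathbb C)=S^{2M+1}\times_{S^1}X(\mathbb C)$, using the unit sphere of this norm. Then $\bar L$ induces a hermitian line bundle on $X_M$, whose class we still call $\ell$.

The unitary group $U(M+1)$ acts on $X_M(\mathbb C)$. The $U(M)$-invariant alternating forms on a tangent space of $\mathbb P^M$ are the polynomials in $\theta$. So the invariant forms on $X_M(\mathbb C)$ are the sums $\sum_{i\le M}\theta^i\alpha_i$, where the $\alpha_i$ are $S^1$-invariant forms on $X(\mathbb C)$, extended using the standard connection. The differential is Cartan's:
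$$d(\theta^i\alpha)=\theta^id\alpha+\theta^{i+1}\iota_V\alpha,$$
where $V$ is a fixed nonzero multiple of the generator of the circle action.

In particular, $c(\ell)=\omega+\mu\theta$, where $\omega$ is the Kähler form on $X(\mathbb C)$ and $d\mu=-\iota_V\omega$. Thus $\mu$ is the moment map. Twisting the linearization adds an integer to $\mu$, so we assume $\mu\ge1$. Then $\ell$ is positive on every $X_M$.

Let $R_M\subset A(X_M)$ be the subring of classes with invariant curvature. For $z\in R_M^j$ with $j\le M$, and $P\in F$, write
$$c(z)=\sum_r\theta^{j-r}z_{[r]},\qquad z|_{P_M}=z_P\,t^j+z'_P\,\varepsilon t^{j-1}.$$
Here $z_{[r]}$ has type $(r,r)$, and $z'_P=0$ if $j=0$. The second expression exists by Lemma 2.1(b), since $P_M=\mathbb P^M_S$. We have
$$z_P=z_{[0]}(P),\qquad \ell_P=\mu(P),\qquad \ell'_P=\operatorname{ht}(P).$$

### The formula

Let $Z\subset X$ be an invariant integral closed subscheme of absolute dimension $\delta$. For $N\le M$ and $z\in R_M^{N+\delta}$,
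$$\deg(z\,t^{M-N}\mid Z_M)=\deg(z\mid Z_N).\tag{4.2}$$
To see this, apply (2.1) to $u_M,\dots,u_{N+1}$ in turn. By invariance, each integral that occurs is a multiple of (4.1).

For $z\in R_M^j$ with $j\le M$, define
$$\langle z\rangle_Z=\deg(z\,t^{M+\delta-j}\mid Z_M).$$
The following version of the Köhler–Roessler formula allows $Z$ to be singular.

**Proposition 4.1.** *There are real numbers $e_P(Z)$, $g_P(Z)$ and a finite list of triples $(\gamma,W,f)$, all independent of $M$, $j$ and $z$, such that*
$$\langle z\rangle_Z=\sum_{P\subset Z}e_P(Z)z'_P+\sum_{P\cap Z\ne\emptyset}g_P(Z)z_P+\sum_{(\gamma,W,f)}\gamma\int_{W(\mathbb C)}\log|f|\;z_{[\dim W_K]}.$$
*Here $\gamma\in\mathbb R$, $W\subset Z$ is a horizontal integral subscheme with $\dim W_K\ge1$, and $f$ is a nonzero rational function on $W$.*

*Proof.* We use induction on $\delta$. If $Z=P\in F$, then $\langle z\rangle_Z=z'_P$. If $Z$ is a closed point of $P$ with residue field $\kappa$, then $\langle z\rangle_Z=z_P\log|\kappa|$.

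Otherwise $Z\not\subset X^T$. A very ample power of $L$ then has two eigensections of different weights that are nonzero on $Z$. Their ratio $f$ has nonzero weight. The components of $\operatorname{div}f$ are invariant, because $\mathbb G_m$ has geometrically connected fibres.

The function $f$ defines a rational section of $\mathcal O(\nu)$ on $Z_M$, for some $\nu\ne0$. This section has divisor $(\operatorname{div}f)_M$, and it has norm $|f(\zeta)|$ at $[u,\zeta]$ when $\|u\|=1$. So (2.1) gives
$$\nu\langle z\rangle_Z=\langle z\rangle_{\operatorname{div}f}-\int_{Z(\mathbb C)}\log|f|\;z_{[\delta-1]},$$
with no integral if $Z$ is vertical. Apply the induction hypothesis to the components of $\operatorname{div}f$. ∎

The second sum can involve sections that meet $Z$ only over finitely many primes. The next lemma controls them.

**Lemma 4.2.** *If $Z$ is horizontal and $P$ meets $Z$, then $\mu(P)\in\mu(Z(\mathbb C))$.*

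*Proof.* Choose an eigensection $s$ of a power of $L$ that does not vanish at some point of $P\cap Z$. It is generically nonzero on both $P$ and $Z$. By Kostant's formula for the moment map, the derivative of $\log\|s\|$ along the action of $\mathbb R_{>0}\subset\mathbb C^*$ is a nonzero constant times $\mu-\mu(P)$. This derivative vanishes at a maximum of $\|s\|$ on $Z(\mathbb C)$. ∎

### Cells

The function $\mu$ is Morse, and its critical points are the fixed points. Its stable and unstable manifolds are the Białynicki-Birula cells. Let $Z_P^\pm\subset X$ be the closures of the two cells of $X_K$ through $P$, labelled so that $\pm(\mu-\mu(P))\ge0$ on them. On the generic fibre they have complementary dimensions and meet only at $P$, transversally.

There is $c_0>0$ such that, on each $X_\sigma$,
$$\pm\log\big(\mu/\mu(P)\big)\ge c_0\operatorname{dist}(\cdot,P)^2\quad\text{on }Z_P^\pm(\mathbb C).\tag{4.3}$$
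Indeed, this holds on a small disc about $P$ in the cell, because the Hessian of $\mu$ along the cell is definite at $P$. On the rest of the cell, the left side is bounded below by a positive constant, by monotonicity along the flow. The inequality passes to the closure.

Put $d_P=\dim (Z_P^+)_K$. For $M>d$, choose $\xi_P\in R_M^{d_P}$ lifting the class of $(Z_P^-)_M$, for example a harmonic lift. By Leray–Hirsch, the $[\xi_P]$ form a basis of $H(X_M)$ over $\mathbb R[t]/(t^{M+1})$. The numbers $(\xi_P)_{P'}$ do not depend on $M$, and
$$(\xi_P)_{P'}=0\ \text{ unless }P'=P\text{ or }\mu(P')<\mu(P),\qquad e_P(Z_P^+)\,(\xi_P)_P=1.\tag{4.4}$$
The first statement follows from (4.3). For the second, apply Proposition 4.1 to $\varepsilon\xi_P$ and $Z_P^+$. By (4.2), the left side of the formula is the intersection number of $Z_P^+$ and $Z_P^-$ on $X_K$, which is $1$.

## 5. Comparing $X$ with $X_N$

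Let $N\ge2d$ and $Y=X_N$. In §§5–6 put $k=N+d+1-2p$.

Leray–Hirsch gives $\dim\operatorname{Prim}^p(Y)=\dim H^p(X)$ for $2p\le N+d$. So only degrees $p\le d$ contribute to $\lambda(Y,\ell)$.

Let $h$ be the harmonic representative of a class in $\operatorname{Prim}^p(Y)$. It is invariant, because the connected group $U(N+1)$ acts by isometries. Write $h=\sum_{j=0}^p\theta^jh_j$, and let $\Lambda$ be the operator on $X(\mathbb C)$.

On $\mathbb P^N$, contracting $\theta^{j+1}$ with $\theta$ gives $(j+1)(N-j)\theta^j$. Primitivity of $h$ therefore reads
$$\Lambda h_j+(j+1)(N-j)\mu^{-1}h_{j+1}=0.$$
Hence
$$h_j=\kappa_j\,\mu^j\Lambda^jh_0,\qquad \kappa_j=(-1)^j\frac{(N-j)!}{j!\,N!}.\tag{5.1}$$
Closedness gives $dh_0=0$ and $dh_1+\iota_Vh_0=0$, so
$$d\Lambda h_0=\mu^{-1}\big(N\iota_Vh_0-d\mu\wedge\Lambda h_0\big).\tag{5.2}$$
By the Kähler identities, $d\Lambda h_0=[d,\Lambda]h_0$ equals $d^*h_0$ up to a fixed pointwise isometry.

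Finally, (2.3) on $Y$ gives, for every $\sigma$ and with $dv=\omega^d/d!$,
$$b([h])=\frac{k!}{N!}\int_{X_\sigma}|h|^2\mu^N\,dv\ \ge\ \frac{k!}{N!}\int_{X_\sigma}|h_0|^2\mu^N\,dv.\tag{5.3}$$
For $\tau\ge0$, these formulas also hold for $\ell+\tau t$, with $\mu+\tau$ in place of $\mu$.

**Proposition 5.1.** $\lambda(X,\ell)\ge\lambda(X_N,\ell)$.

*Proof.* By Theorem 3.3, $g(\tau)=\lambda(Y,\ell+\tau t)$ is concave on $[0,\infty)$. We show that $g$ is bounded below and that $\limsup_{\tau\to\infty}g(\tau)\le\lambda(X,\ell)$. A concave function that is bounded below on $[0,\infty)$ is nondecreasing, so this suffices. Throughout the proof $N$ is fixed.

*Convergence of forms.* Let $h$ be primitive and harmonic for $\ell+\tau t$. Put $x=[h_0]\in H^p(X)$, and let $h^x$ be its $\omega$-harmonic representative. By (5.2) and elliptic estimates, the Sobolev norms satisfy
$$\|h_0-h^x\|_{i+1}\le C_i\tau^{-1}\|h_0\|_i\qquad(i\ge0,\ \tau\ge1).$$
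Together with (5.1), this shows that $[h]\mapsto x$ is injective for large $\tau$. It is then bijective, by dimension. We use it to regard $q_\tau$ and $b_\tau$ as quadratic forms on $H^p(X)$. For fixed $x$,
$$\tau^{-j}h_j\longrightarrow\kappa_j\Lambda^jh^x\quad\text{in }C^\infty.\tag{5.4}$$

*Convergence of lifts.* Let $\beta$ be an $S^1$-invariant curvature form on $X$, with class $\sum n_P[Z_P^-]$. The Green operator gives an invariant solution of $dd^c\eta=\beta-\sum n_Pc(\xi_P)|_X$. View $\eta$ as an invariant form on $Y(\mathbb C)$, and put
$$\Phi(\beta)=\sum n_P\xi_P+a(\eta)\in R_N.$$
Then $c(\Phi(\beta))|_X=\beta$. Both $n_P$ and $\eta$ depend linearly and continuously on $\beta$.

We can write $h-c(\Phi(h_0))=\theta h'$. Since $p\le N$, the invariant form $h'$ is closed, and multiplication by $t$ is injective on $H^{p-1}(Y)$. So $h'$ is again a curvature. Iterating gives
$$h=\sum_j\theta^jc(\Phi(\beta_j)),$$
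where $\beta_j-h_j$ is a continuous linear function of $h_0,\dots,h_{j-1}$ that does not depend on $\tau$. By (5.4), $\tau^{-j}\beta_j\to\kappa_j\Lambda^jh^x$. A harmonic lift of $[h]$ is
$$z_\tau=\sum_j(\tau t)^j\,\Phi(\tau^{-j}\beta_j).$$

*The limit.* Expand $\tau^{-N}\deg(z_\tau^2(\ell+\tau t)^k)$. Since $t^{N+1}=0$, it converges, and only the terms containing exactly $(\tau t)^N$ survive. So $\tau^{-N}q_\tau$ converges on $H^p(X)$. By (5.3), $\tau^{-N}b_\tau(x)$ is bounded below by a positive constant times $\|h^x\|_0^2$. Hence $g$ is bounded below.

If $x\in\operatorname{Prim}^p(X)$, then $\Lambda h^x=0$, so $\tau^{-j}\beta_j\to0$ for $j\ge1$. Using (4.2), we get
$$\tau^{-N}q_\tau(x)\to(-1)^p\binom kN\deg\big(\Phi(h^x)^2\ell^{k-N}t^N\big)=\binom kN q_X(x).$$
Likewise $\tau^{-N}b_\tau(x)\to\binom kNb_X(x)$, because $k\binom{k-1}N=(k-N)\binom kN$. Choosing $x$ to attain $\lambda(X,\ell)$ finishes the proof. ∎

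## 6. The anomaly is negligible

**Proposition 6.1.** *If $\operatorname{ht}(P)=0$ for all $P\in F$, then $\lambda(X_N,\ell)=O(N^{-1/2})$.*

*Proof.* Let $x\in\operatorname{Prim}^p(X_N)$ satisfy $b(x)=N$, and let $h=\sum\theta^jh_j$ be its harmonic representative. We must show that $|q(x)|\le C\sqrt N$. Here and below, $C$ denotes constants independent of $N$ and $x$.

*Step 1: pointwise bounds.* Since $k!/N!\asymp N^{d+1-2p}$, (5.3) gives
$$\int|h_0|^2\mu^Ndv\le CN^{2p-d}.$$
Fix $\zeta\in X(\mathbb C)$. Let $B$ be the ball about $\zeta$ of radius
$$\rho=\rho_0\big(\sqrt N+N|V(\zeta)|\big)^{-1},$$
where $\rho_0$ is a fixed number less than the injectivity radius. On $B$ we have $N|V|\le N|V(\zeta)|+CN\rho\le C/\rho$. So $\mu^N$ varies by a bounded factor on $B$, and (5.2) gives
$$|(d+d^*)h_0|\le C\rho^{-1}|h_0|\quad\text{on }B.$$

Rescale $B$ to unit size. The rescaled metrics are uniformly controlled in $C^\infty$. The interior $W^{1,s}$ estimates for the elliptic operator $d+d^*$, alternated finitely many times with the Sobolev embedding, give
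$$|h_0(\zeta)|^2\le C\rho^{-2d}\int_B|h_0|^2dv.$$
Put $w_N=(1+\sqrt N|V|)^d$. It follows that $|h_0|\le CN^pw_N\mu^{-N/2}$. By (5.1), the component of $h$ of type $(r,r)$ on $X$ satisfies
$$|h_{p-r}|\le CN^rw_N\,\mu^{-N/2}.\tag{6.1}$$

*Step 2: the anomaly integrals.* Let $W\subset Z_P^\pm$ be a fixed horizontal integral subscheme with $r=\dim W_K\ge1$. Let $f$ be a fixed nonzero rational function on $W$. We claim that
$$N^r\int_{W(\mathbb C)}\big|\log|f|\big|\;w_N\,\mu^{\mp N/2}\,\omega^r\le C\sqrt N\,\mu(P)^{\mp N/2}.\tag{6.2}$$

Put $\varrho=\operatorname{dist}(\cdot,P)$. From $|V|\le C\varrho$ and (4.3) we get
$$w_N\,(\mu/\mu(P))^{\mp N/2}\le Ce^{-c_0N\varrho^2/4}\quad\text{on }W(\mathbb C).$$
By Lelong's volume bound for analytic sets, $W(\mathbb C)\cap\{\varrho<R\}$ has volume at most $CR^{2r}$. Hence $\int_{W(\mathbb C)}e^{-c_1N\varrho^2}\omega^r=O(N^{-r})$ for every $c_1>0$.

Also, $\log|f|$ lies in every $L^s(W(\mathbb C),\omega^r)$ with $s<\infty$, as one sees on a resolution. Hölder's inequality with $s=2d$ bounds the left side of (6.2) by $CN^{r/(2d)}\mu(P)^{\mp N/2}$. This proves the claim.

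*Step 3: residues on the ascending cells.* Put $M=N+d+1$. Since $p\le N$, the expression $\sum\theta^jh_j$ is also a closed form on $X_M(\mathbb C)$, and $H^p(X_M)=H^p(X_N)$. So this form is the curvature of some $z\in R_M^p$. The restriction of $z$ to $X_N$ is a harmonic lift of $x$. By (6.1),
$$|z_P|\le C\mu(P)^{-N/2}.\tag{6.3}$$

For $d_P<p$, we may add to $z$ a multiple of $\varepsilon t^{p-1-d_P}\xi_P$ without changing its curvature. Treat these $P$ in decreasing order of $\mu(P)$. By (4.4), we can arrange that $z'_P=0$ whenever $d_P<p$. We claim that then
$$|z'_P|\le C\sqrt N\,\mu(P)^{-N/2}\qquad\text{for all }P\in F.\tag{6.4}$$

Use descending induction on $\mu(P)$. We may assume $d_P\ge p$. Then $\langle z\rangle_{Z_P^+}=0$, because its definition contains the factor $t^{M+1}$. Apply Proposition 4.1 to $Z_P^+$. The coefficient of $z'_P$ is nonzero by (4.4). The remaining terms are of three kinds.

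- Terms $z'_{P'}$ have $\mu(P')>\mu(P)$ by (4.3), so the induction hypothesis applies.
- Terms $z_{P'}$ have $\mu(P')\ge\mu(P)$ by Lemma 4.2, so (6.3) applies.
- The integrals are bounded by (6.1) and (6.2).

Each is $O(\sqrt N\mu(P)^{-N/2})$, which proves (6.4).

*Step 4: residues on the descending cells.* Put $y=z\ell^k\in R_M$. Its degree is $N+d+1-p\le M$. Since all the heights $\operatorname{ht}(P)$ vanish,
$$y_P=\mu(P)^kz_P,\qquad y'_P=\mu(P)^kz'_P.$$
The difference $k-N$ is bounded, so both numbers are $O(\sqrt N\mu(P)^{N/2})$. Expanding $(\omega+\mu\theta)^k$ and using (6.1) gives
$$|y_{[r]}|\le CN^rw_N\,\mu^{N/2}.$$
By Lemma 4.2, every $P'$ that meets $Z_P^-$ has $\mu(P')\le\mu(P)$. Proposition 4.1 and (6.2) therefore yield
$$|\langle y\rangle_{Z_P^-}|\le C\sqrt N\,\mu(P)^{N/2}.\tag{6.5}$$

*Step 5: conclusion.* Write
$$[z]=\sum_{d_P\le p}n_P\,[t^{p-d_P}\xi_P].$$
By (4.4), $n_P$ is a fixed linear combination of the $z_{P'}$ with $\mu(P')\ge\mu(P)$. So (6.3) gives $|n_P|\le C\mu(P)^{-N/2}$.

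On $X_N$ the class $y$ has curvature zero, by (2.3). Equations (2.2) and (4.2) give
$$(-1)^pq(x)=\deg\big((yz)|_{X_N}\big)=\sum_Pn_P\deg\big(y\,t^{p-d_P}\mid(Z_P^-)_N\big)=\sum_Pn_P\langle y\rangle_{Z_P^-}.$$
By (6.5), the exponential factors cancel in each term. Hence $|q(x)|\le C\sqrt N$. ∎

## 7. Proofs of the main results

**Theorem 7.1.** *In the setting of §4,*
$$\lambda(X,\ell)>\min_{P\in F}\operatorname{ht}(P).$$

*Proof.* Rescaling the metric shifts both sides equally, so assume that the minimum is $0$. We modify the metric to make every fixed point have height $0$.

For each $P$ and $\sigma$, choose a function $\psi_P\le0$ on $X_\sigma$ that is smooth away from $P$, equals $\log|\zeta|^2$ in local coordinates centred at $P$, and vanishes near the other fixed points. Then $dd^c\psi_P\ge-C\omega$ away from $P$.

Given $\delta>0$, choose a smooth convex function $\chi_P$ on $(-\infty,0]$ with
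$$\chi_P(0)=0,\qquad 0\le\chi_P'\le\delta,\qquad \chi_P=-2\operatorname{ht}(P)/[K:\mathbb Q]\ \text{ near }-\infty.$$
Then $\chi_P\circ\psi_P$ is smooth and $dd^c(\chi_P\circ\psi_P)\ge-C\delta\omega$. Let $f$ be the average, under $S^1$ and complex conjugation, of
$$\delta|V|^2-\sum_P\chi_P\circ\psi_P.$$

For small $\delta$, the class $\ell_0=\ell-a(f)$ comes from an invariant metric of positive curvature, and all fixed points have $\ell_0$-height $0$. Propositions 5.1 and 6.1 give
$$\lambda(X,\ell_0)\ge\lim_{N\to\infty}\lambda(X_N,\ell_0)=0.$$
Since $f\ge\delta|V|^2>0$ away from finitely many points, Lemma 3.2 gives $\lambda(X,\ell)>\lambda(X,\ell_0)$. ∎

**Proof of Theorem A.** Embed $X$ equivariantly in a projective bundle over $S$, using a power of $L$. A cocharacter that separates the weights of this embedding has the same fixed scheme as $T$. So we may assume $T=\mathbb G_m$.

The fixed scheme of a torus acting on a smooth scheme is smooth. Thus $X^T$ is finite étale over $S$, and it becomes a union of sections over a connected finite étale Galois cover $S'\to S$. Theorem 7.1 and Lemma 3.1 give (HL) and (HI) for $X_{S'}$.

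Pull-back identifies $A(X)$ with the Galois invariants of $A(X_{S'})$. It commutes with $\ell$ and multiplies degrees by a positive integer. Both statements therefore descend to $X$. ∎

**Proof of Corollary B.** Take $G$ simply connected, so that the line bundle is linearized. The natural metric is invariant under the compact form attached to a Chevalley basis, and it is normalized so that the base point has height $0$.

The fixed points of the maximal torus are the Weyl translates of the base point. Every Weyl group element has a representative lying both in $G(\mathbb Z)$ and in the compact form. So all fixed points have height $0$, and Theorem A applies. ∎

**Proof of Corollary C.** Make the same reductions as for Theorem A, and let $s_1,\dots,s_n$ be the given eigensections. For an integer $r\ge1$, the condition $\sum_i\|s_i\|_r^{2r}=1$ defines a smooth invariant metric $\|\cdot\|_r$ on $L$ with semipositive curvature. Each fixed point has height $\ge0$ for this metric, because some $s_i$ is nonzero there and has norm $\le1$.

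For large $r$, the given metric satisfies $\sum_i\|s_i\|^{2r}<1$, so $\|\cdot\|<\|\cdot\|_r$ everywhere. Take a weighted geometric mean of $\|\cdot\|_r$ and an invariant metric of positive curvature, with small weight on the latter, and rescale slightly. This gives an invariant metric $\|\cdot\|'>\|\cdot\|$ of positive curvature for which the fixed points have height $\ge0$.

Theorem 7.1 gives $\lambda>0$ for $\|\cdot\|'$. Lemma 3.2 gives $\lambda>0$ for $\|\cdot\|$, and Lemma 3.1 completes the proof. ∎
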